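# The real polynomial hierarchy lies in the third level of the counting hierarchy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that first-order sentences over the reals with any fixed number of quantifier blocks can be decided in $\mathsf{BPP}^{\mathsf C_2\mathsf P}\subseteq\mathsf C_3\mathsf P$. As in Toda's theorem, the level does not depend on the number of blocks. The best previous bounds were $\mathsf C_{9w+17}\mathsf P$ for $w$ blocks and $\mathsf{BPP}^{\mathsf C_3\mathsf P}$ for one block. We also prove the conjecture of Schaefer and Štefankovič that every level of the real hierarchy is captured by strict inequalities over closed bounded domains.

## 1. Introduction

Let $\Sigma_w\mathbb R$ be the class of languages that reduce in polynomial time to deciding sentences
$$\exists x_1\in\mathbb R^n\ \forall x_2\in\mathbb R^n\cdots Q_wx_w\in\mathbb R^n\quad\varphi(x_1,\dots,x_w),$$
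where $\varphi$ is a Boolean combination of integer polynomial inequalities and $n$ is part of the input. Thus $\Sigma_1\mathbb R=\exists\mathbb R$. The *real polynomial hierarchy* is $\mathsf{RPH}=\bigcup_w\Sigma_w\mathbb R$. The counting hierarchy $\mathsf{CH}$ has levels $\mathsf C_1\mathsf P=\mathsf{PP}$ and $\mathsf C_{k+1}\mathsf P=\mathsf{PP}^{\mathsf C_k\mathsf P}$.

### Previous results

Until 2026 the best upper bound for $\exists\mathbb R$ and for $\mathsf{RPH}$ was $\mathsf{PSPACE}$ [Ca, Re]. Allender, Bürgisser, Kjeldgaard-Pedersen and Miltersen [ABKM] had placed sign testing for arithmetic circuits in $\mathsf{CH}$. Andrews, Garg and Schost [AGS] then placed complex feasibility in $\mathsf{CH}$. Meiburg [Me], in a preprint that credits its proofs to ChatGPT, obtained
$$\exists\mathbb R\subseteq\mathsf{BPP}^{\mathsf C_3\mathsf P}\subseteq\mathsf C_4\mathsf P,\qquad \Sigma_w\mathbb R\subseteq\mathsf C_{9w+17}\mathsf P.$$
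That paper reaches $\mathsf{BPP}^{\mathsf C_2\mathsf P}$ for the special case of semidefinite feasibility. It also reports a similar proof of containment in $\mathsf{CH}$ by OpenAI, with the bound $\exists\mathbb R\subseteq\mathsf C_{26}\mathsf P$.

Toda [To] showed that a fixed amount of counting simulates any constant number of Boolean alternations. The bounds above leave open whether the same holds for real alternations. The real analogue of Toda's theorem by Basu and Zell [BZ] does not answer this question, because its oracle computes Betti numbers.

### New results

**Theorem 1.** $\mathsf{RPH}\subseteq\mathsf{BPP}^{\mathsf C_2\mathsf P}\subseteq\mathsf C_3\mathsf P$.

This removes the dependence of the level on $w$, and it lowers the bound for $\exists\mathbb R$ itself by one level. The exponent of the running time does depend on $w$. One consequence is that $\mathsf{RPH}\ne\mathsf{CH}$ unless $\mathsf{CH}$ collapses to its third level.

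Define $\text{bc-}\Sigma_w^{<}\mathbb R$ like $\Sigma_w\mathbb R$, except that all variables range over $[-1,1]$ and $\varphi$ is built from strict inequalities using only $\wedge$ and $\vee$. The revised version of [SŠ] conjectures that this restriction loses nothing. It records the case $w=1$, due to Ouaknine and Worrell, proves the case $w=2$, and leaves $w\ge3$ open. The first step of our proof settles the remaining cases.

**Theorem 2.** $\Sigma_w\mathbb R=\text{bc-}\Sigma^<_w\mathbb R$ for every $w\ge2$.

### Method

Our method resembles the strategy that Sombra and Yger [SY] use to bound multivariate residues. They first use elimination, with control of degrees and heights, to replace a system by univariate polynomials in separated variables. They then work with traces over the separated system, whose denominators and heights are explicit. We treat quantified sentences in three steps.

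1. We turn the sentence into a min–max game on cubes, with a gap (§3). The pigeonhole argument over scales is in the spirit of Gabrielov and Vorobjov [GV].
2. We separate the variables (§4). Each variable is restricted to a finite set obtained from the roots of one univariate polynomial, independent of the earlier moves. The construction is related to the joins of [BZ].
3. We express the value of this finite game through traces over the separated system, with one explicit denominator (§8). The result is a single integer, whose sign we compute from its residues modulo primes (§§5–6).

Several tools come from earlier work. Chinese remaindering in $\mathsf{CH}$ is from [ABKM], and formal homotopy in $\mathsf{CH}$ is from [AGS]. Quintic critical systems, labelling roots by ranks, and merging the last exponential sum with a randomized sign test all appear in [Me]. That paper uses two nested exponential products. We need only one, because we put the rank of a root in an exponent and select roots by a trace.

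## 2. Conventions and tools

Fix $w$. *Exponential* means at most $2^{\mathrm{poly}(s)}$, where $s$ is the input length. A *circuit* is a division-free arithmetic circuit with constants $0,\pm1$. We write $\|F\|_1$ for the sum of the absolute values of the coefficients of $F$. If $F$ has a polynomial-size circuit, then $\deg F$ and $\log\|F\|_1$ are exponential.

A first-order formula is *short* if it has polynomial length and a bounded number of quantifier blocks. Its atoms may use circuits, and divisions by nonzero quantities, since one more block can quantify the gate values.

We use the following standard facts.

**(F1)** A short formula is equivalent, over all real closed fields, to a quantifier-free formula whose polynomials have exponential degree and integer coefficients of exponential bit length [BPR, Theorem 14.16].

**(F2)** An existential formula with free variables $y$ can be converted in polynomial time to the form $\exists z\ f(y,z)=0$, where $f$ is an explicitly listed nonnegative integer polynomial of degree at most 4. Hence the matrix of a $w$-block sentence can be taken to be $f=0$ or $f>0$ for such an $f$, without adding blocks [SŠ].

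**(F3)** A semialgebraic family of nonempty sets has a semialgebraic selection. A semialgebraic map on $\mathbb R^n$ is $C^1$ outside the zero set of a nonzero polynomial. A semialgebraic set has finitely many connected components and is a finite disjoint union of smooth semialgebraic manifolds. The critical values of a smooth semialgebraic map lie in the zero set of a nonzero polynomial [BCR].

**(F4)** The class $\mathsf{GapP}^{\mathsf{PP}}$ contains the integer-valued functions of $\mathsf{FP}^{\mathsf{PP}}$. It is closed under uniform sums of exponentially many terms and uniform products of polynomially many factors [FFK]. Its functions are computable in polynomial time with a $\mathsf C_2\mathsf P$ oracle.

**(F5)** One can sample in polynomial time a system of affine equations over $\mathbb F_2$, with solution set $S\subseteq\{0,1\}^\ell$, such that every fixed nonempty $X\subseteq\{0,1\}^\ell$ satisfies $|X\cap S|=1$ with probability $\Omega(1/\ell)$ [VV].

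The *dominant* monomial of a nonzero polynomial in $e_1,\dots,e_m$ is found by minimizing the exponent of $e_m$, then that of $e_{m-1}$, and so on. We say that a formula holds *for $1\gg e_1\gg\dots\gg e_m>0$* if its quantifier-free form holds when each polynomial is given the sign of its dominant coefficient. Equivalently, it holds when real numbers $e_1,\dots,e_m>0$ are chosen successively small enough. It is also equivalent that it holds in the real closure of $\mathbb R(e_1,\dots,e_m)$, ordered by dominant coefficients.

The following consequence of (F1) is standard.

**Lemma 3.** Let $\Theta(e_1,\dots,e_m)$ be a short formula. There is a polynomially bounded integer $\pi$, depending only on bounds for the length and the number of blocks, such that $\Theta$ holds for $1\gg e_1\gg\dots\gg e_m>0$ if and only if it holds at
$$\varepsilon_i=2^{-2^{i\pi}}\qquad(1\le i\le m).$$
The integers $1/\varepsilon_i$ have polynomial-size circuits.

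*Proof.* By (F1), choose $4D=2^\pi$ so that every polynomial $F$ in the quantifier-free form has $\deg F\le D$ and $\|F\|_1\le2^D$. Compare a nondominant monomial of $F$ with the dominant one, and let $i$ be the largest index at which their exponents differ. Their ratio at $\varepsilon$ is at most
$$\varepsilon_i\prod_{l<i}\varepsilon_l^{-D}\le2^{-(4D)^i/2}\le2^{-2D}.$$
So the dominant term determines the sign of $F(\varepsilon)$. The circuits use repeated squaring. ∎

## 3. A compact normal form

Let $\Phi=Q_1x_1\cdots Q_wx_w\,\varphi$ be the input sentence, with $x_i\in\mathbb R^n$ and $\varphi$ as in (F2). Write $\operatorname{opt}^i$ for $\max$ if $Q_i=\exists$, and for $\min$ if $Q_i=\forall$. Write $\overline{\operatorname{opt}}^{\,i}$ for the opposite operation.

**Proposition 4.** In polynomial time one can construct polynomials $G_l(y_1,\dots,y_w)$, and an expression $\Lambda$ built from them by $w$ levels of finite minima and maxima, with the following properties.

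1. Let each block $y_i$ range over a cube $[-1,1]^{n_i}$. Then $\operatorname{opt}^1_{y_1}\cdots\operatorname{opt}^w_{y_w}\Lambda$ is at least $1$ if $\Phi$ is true, and at most $-1$ if $\Phi$ is false.
2. Each $G_l$ is an explicitly listed integer polynomial in $y$ and in numbers $1/\varepsilon_1,\dots,1/\varepsilon_m$ as in Lemma 3. Its degree is at most 4 in $y$ and at most 5 in these numbers.

*Proof.* Put $N=wn$, $\ell_w=1$, $\ell_{i-1}=1+(N+1)\ell_i$, and $m=\ell_0$. Let $R_a=1/e_a$ for $1\le a\le m$. For $0\le a\le m-\ell_i$, define functions $V_i^a(x_1,\dots,x_i)$ by
$$V_w^a=\begin{cases}2-R_{a+1}f&\text{if $\varphi$ is } f=0,\\ R_{a+1}f-2&\text{if $\varphi$ is }f>0,\end{cases}$$
$$V_{i-1}^a=\operatorname{opt}^i_{\|x_i\|_\infty\le R_{a+1}}\ \overline{\operatorname{opt}}^{\,i}_{0\le j\le N}\ V_i^{a+1+j\ell_i}.$$

The expression $V_0^0$ has $(N+1)^w$ leaves. Give different branches different bound variables, and rescale every variable to $[-1,1]$. Finite minima and maxima are monotone in their arguments, so optimizations over disjoint variables can be moved to the front, one level at a time. This puts $V_0^0$ in the required shape.

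The statements $V_0^0\ge1$ and $V_0^0\le-1$ are therefore short formulas in $e$. By Lemma 3, it suffices to prove the gap in the real closure $\mathbb K$ of $\mathbb R(e_1,\dots,e_m)$. All optima are attained there, by Tarski's transfer principle.

Let $O_a\subseteq\mathbb K$ consist of the elements bounded in absolute value by an element of $\mathbb R[R_1,\dots,R_a]$. This is a convex subring. Hence it is a valuation ring, with maximal ideal $\mathfrak m_a$ and real closed residue field $O_a/\mathfrak m_a$ [CD]. We have $O_a\subseteq O_{a+1}$ and $\mathfrak m_a\supseteq\mathfrak m_{a+1}$. The element $R_{a+1}$ exceeds every element of $O_a$ and is a unit of $O_{a+1}$.

Call a position $x=(x_1,\dots,x_i)$ *stable on $[a,b]$* if its coordinates lie in $O_a$ and, for every real polynomial $g$,
$$g(x)\in\mathfrak m_a\ \Longrightarrow\ g(x)\in\mathfrak m_b.$$
In that case the residues of $x$ in the fields $O_c/\mathfrak m_c$, for $a\le c\le b$, satisfy the same sign conditions. By quantifier elimination they satisfy the same formulas. Call $x$ *true* if these residues satisfy $Q_{i+1}x_{i+1}\cdots Q_wx_w\,\varphi$, and *false* otherwise. Stability and the truth value pass to subintervals.

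**Claim.** If $x=(x_1,\dots,x_i)$ is stable on $[a,a+\ell_i]$, then $V_i^a(x)\ge1$ when $x$ is true, and $V_i^a(x)\le-1$ when $x$ is false.

We use downward induction on $i$. Let $i=w$. If the residue of $f(x)$ is zero, then $R_{a+1}f(x)\in\mathfrak m_{a+1}$, so $0\le R_{a+1}f(x)<1$. Otherwise $f(x)$ is a positive unit of $O_a$, so $R_{a+1}f(x)>3$. This proves the base case.

Now let $x=(x_1,\dots,x_{i-1})$ be stable on $[a,b]$, where $b=a+\ell_{i-1}$. Assume $Q_i=\exists$. The universal case follows by exchanging true with false and changing signs.

*Suppose $x$ is true.* Let $\bar x$ be its residue in $O_b/\mathfrak m_b$. By stability, every nonzero element of $\mathbb R[\bar x]$ is a unit of the convex subring $O_a/\mathfrak m_b$. This subring therefore contains the field $\mathbb R(\bar x)$. Being convex, it also contains the real closure $k$ of that field in $O_b/\mathfrak m_b$.

Choose a witness for $\exists x_i$ in $k^n$ and lift it to $x_i\in O_a^n$. Then $\|x_i\|_\infty\le R_{a+1}$. Every nonzero element of $k$ is a unit of $O_a/\mathfrak m_b$, so $(x,x_i)$ is stable on $[a,b]$, and it is true. By induction, $V_i^{a+1+j\ell_i}(x,x_i)\ge1$ for every $j$. Hence $V_{i-1}^a(x)\ge1$.

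*Suppose $x$ is false.* Take any $x_i$ with $\|x_i\|_\infty\le R_{a+1}$. The ideals
$$I_c=\{g:\ g(x,x_i)\in\mathfrak m_c\},\qquad a+1\le c\le b,$$
form a descending chain of primes in a real polynomial ring in at most $N$ variables. The chain has at most $N$ strict steps. So it is constant on one of the $N+1$ intervals $[a+1+j\ell_i,\ a+1+(j+1)\ell_i]$. On that interval $(x,x_i)$ is stable and false, so the corresponding value is at most $-1$. Hence $V_{i-1}^a(x)\le-1$, and the claim is proved.

The empty position is stable on $[0,m]$, and it is true exactly when $\Phi$ is. ∎

**Proof of Theorem 2.** The inclusion $\supseteq$ is clear. For the converse, the optima in Proposition 4 are attained, so $\Phi$ is equivalent to
$$Q_1y_1\in[-1,1]^{n_1}\cdots Q_wy_w\in[-1,1]^{n_w}\quad \Lambda>0.$$
The condition $\Lambda>0$ is an $\wedge,\vee$-combination of the strict inequalities $(\varepsilon_1\cdots\varepsilon_m)^5G_l>0$. Their left sides are explicitly listed polynomials in $y$ and $\varepsilon$.

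It remains to remove the constants. Since $w\ge2$, there is a universal block. Add variables $u_0,\dots,u_{m\pi}\in[-1,1]$ to it, and replace each $\varepsilon_a$ by $u_{a\pi}$. Then take the disjunction of the matrix with
$$(2u_0-1)^2+\sum_{i<m\pi}(u_{i+1}-u_i^2)^2>0.$$
This inequality fails only at the point $u_i=2^{-2^i}$, so the truth value is unchanged. ∎

## 4. Separating the variables

A *quintic system* is a system
$$z_i^5=P_i(z_1,\dots,z_m)\qquad(1\le i\le m),$$
where the $P_i$ are integer polynomials of degree at most 4, given by circuits. The leading monomials $z_i^5$ are monic and pairwise coprime. So the quotient ring is a free $\mathbb Z$-module of rank $5^m$, with basis the monomials whose exponents are all below 5.

Let $\chi\in\mathbb Z[X]$ be the characteristic polynomial of multiplication by $z_1$. The *spectrum* of the system is the multiset of roots of $\chi$. As a set, it consists of the first coordinates of the complex solutions. Its elements are algebraic integers, and it is invariant under complex conjugation. Considering the largest coordinate of a solution shows that every element $\alpha$ satisfies
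$$|\alpha|\le\max(1,\|P_1\|_1,\dots,\|P_m\|_1).\tag{1}$$
The *move set* of the system is $\{\alpha+\bar\alpha:\alpha\text{ in the spectrum}\}\subset\mathbb R$.

Pad the blocks of Proposition 4 to a common length, which we again call $n$. Let $\psi(t)=2t/(1+t^2)$, applied coordinatewise. It maps both $\mathbb R$ and $[-1,1]$ onto $[-1,1]$, and it is at most two-to-one. Define
$$v_w(t)=\Lambda(\psi(t)),\qquad v_{j-1}(x)=\operatorname{opt}^j_{y\in\mathbb R^n}v_j(x,y)\quad(x\in\mathbb R^{(j-1)n}).$$
Each $v_j$ is continuous, depends only on $\psi$ of its arguments, and has a graph defined by a short formula. The number $v_0$ is the value in Proposition 4.

**Proposition 5.** In polynomial time one can construct quintic systems with move sets $T_1,\dots,T_w$ such that
$$\Phi\iff Q_1t_1\in T_1^n\ \cdots\ Q_wt_w\in T_w^n\quad\Lambda(\psi(t))>0.\tag{2}$$

The main point is that optimal moves are components of critical points of one small smooth function. We start with a form of the first-order condition from nonsmooth optimization.

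**Lemma 6.** Let $L(y,z)$ be smooth and semialgebraic on $\mathbb R^n\times\mathbb R^m$, and let $v(y)$ be continuous and semialgebraic. Suppose that, for every $y$, the set
$$Z(y)=\{z\in[-1,1]^m:\ \nabla_zL(y,z)=0,\ L(y,z)=v(y)\}$$
is nonempty. If $y^*$ is a local extremum of $v$, then there are $z_0,\dots,z_n\in Z(y^*)$ and convex weights $\lambda_0,\dots,\lambda_n$ with $\sum_i\lambda_i\nabla_yL(y^*,z_i)=0$.

*Proof.* Suppose not. The set $Z(y^*)$ is compact. By Carathéodory's theorem and strict separation, there are $u\in\mathbb R^n$ and $\kappa>0$ with $\langle u,\nabla_yL(y^*,z)\rangle>\kappa$ for all $z\in Z(y^*)$. The graph of $Z$ is closed and the cube is compact. So the same inequality holds for all $y$ in a ball around $y^*$ and all $z\in Z(y)$.

By (F3), choose a selection $z(y)\in Z(y)$ that is $C^1$ outside the zero set $H$ of a nonzero polynomial. Outside $H$, the chain rule gives $\nabla v(y)=\nabla_yL(y,z(y))$. Thus $\partial_uv>\kappa$ at the points of the ball outside $H$.

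A line through a point $y\notin H$ meets $H$ in finitely many points. Hence $v(y+su)-v(y)\ge\kappa s$ whenever $s\ge0$ and the segment lies in the ball. By continuity this also holds for $y\in H$. So $v$ is strictly increasing along a line through $y^*$, a contradiction. ∎

Define rational functions without real poles by
$$L_w(t;z)=\sum_l(3z_l^2-2z_l^3)\,G_l(\psi(t)),$$
$$L_{j-1}(x;\,y,\lambda_1,\dots,\lambda_n,z_0,\dots,z_n)=\sum_{i=0}^n\lambda_iL_j(x,y;z_i),\qquad\lambda_0=1-\sum_{i=1}^n\lambda_i.$$
In the second formula, each $z_i$ is a new copy of all the variables after the semicolon in $L_j$. Each step multiplies the size by $O(n)$. So every $L_j$, and its gradient, can be evaluated with polynomially many arithmetic operations, dividing only by quantities of the form $1+t^2$.

**Lemma 7.**

(a) For all $j$ and $x$, the function $L_j(x;\cdot)$ has a critical point with all coordinates in $[-1,1]$ and with value $v_j(x)$.

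(b) Let $j\ge1$ and $c\in\mathbb R^n$. Every optimizer of $v_j(x,y)+\langle c,\psi(y)\rangle$ over $y\in\mathbb R^n$ is the $y$-component of a critical point of $L_{j-1}(x;\cdot)+\langle c,\psi(y)\rangle$.

*Proof.* For (a) with $j=w$, the value $v_w(t)$ equals some $G_l(\psi(t))$. Take $z$ to be the $l$-th standard basis vector.

Assume (a) for $j$. Apply Lemma 6 at an optimizer $y^*$ to
$$L=L_j(x,y;z)+\langle c,\psi(y)\rangle,\qquad v=v_j(x,y)+\langle c,\psi(y)\rangle.$$
The function in (b) equals $\sum_i\lambda_iL(y,z_i)$. Consider the point supplied by Lemma 6. The $y$-derivatives vanish by that lemma. The $z_i$-derivatives vanish because $z_i\in Z(y^*)$. The $\lambda_i$-derivative is $L(y^*,z_i)-L(y^*,z_0)=0$. This proves (b).

Taking $c=0$ and an optimizer in $[-1,1]^n$ proves (a) for $j-1$. ∎

**Proof of Proposition 5.** We construct $T_1,\dots,T_w$ in order. Given the earlier sets, put $X=T_1^n\times\dots\times T_{j-1}^n$. We will ensure that
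$$\forall x\in X\ \ \exists y\in T_j^n\qquad|v_j(x,y)-v_{j-1}(x)|<\frac1{2w}.\tag{3}$$
By backward induction, the game restricted to these sets then has value within $1/2$ of $v_0$. This gives (2).

The set $X$ is finite. It is defined by an existential formula of polynomial size, which quantifies the real and imaginary parts of solutions of the earlier systems.

*Step 1: a finite set containing nearly optimal moves.* Fix $x\in X$. Write $\zeta=(y,\lambda,z_0,\dots,z_n)$ and
$$V(c,\zeta)=L_{j-1}(x;\zeta)+\langle c,\psi(y)\rangle.$$
Partition $\{(c,\zeta):\nabla_\zeta V=0\}$ into finitely many smooth semialgebraic manifolds. On each of them,
$$dV=\sum_i\psi(y_i)\,dc_i.$$
By (F3), outside the zero set of a nonzero polynomial, $c$ is a regular value of the projection from every one of these manifolds. Near a point above such a $c$, the manifold has local coordinates $(c,\eta)$. The displayed identity shows that $V$ does not depend on $\eta$. Hence $\psi(y_i)=\partial V/\partial c_i$ does not depend on $\eta$ either. The fibre has finitely many connected components, so only finitely many $y$ occur above $c$.

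Let $Y(c)\subseteq\mathbb R$ be the set of all coordinates $y_i$ of these critical points, as $x$ ranges over $X$. It has an existential definition of polynomial size. The statement
$$\text{“$Y(c)$ contains no open interval, and $\textstyle\sum_ic_i<1/(8w)$”}$$
is a short formula in $c$. We have just shown that it holds for $1\gg c_1\gg\dots\gg c_n>0$. Lemma 3 gives an explicit $c$ at which it holds.

Fix this $c$ and put $Y=Y(c)$. The set $Y$ is semialgebraic and contains no interval, so it is finite. By Lemma 7(b), for every $x\in X$ there is $y\in Y^n$ with
$$|v_j(x,y)-v_{j-1}(x)|\le2\sum_ic_i<\frac1{4w}.\tag{4}$$

*Step 2: approximating $Y$ by a move set.* By (F2), compute a nonnegative integer polynomial $f$ of degree at most 4 with $Y=\{2z_1:f(z)=0\}$. For $K>0$, the critical equations of $g_K=\sum_iz_i^6+6Kf$ are
$$z_i^5=-K\,\partial_if(z).\tag{5}$$

Take a real zero $z^0$ of $f$. Choose $\delta>0$ so that every zero of $f$ in the slab $|z_1-z_1^0|\le\delta$ has first coordinate $z_1^0$. Let $z^K$ minimize $g_K$ on this slab. Since $g_K(z^K)\le\sum_i(z_i^0)^6$, the points $z^K$ are bounded and $f(z^K)\to0$ as $K\to\infty$. Therefore $z_1^K\to z_1^0$. For large $K$ the minimizer is interior, so it solves (5).

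Let $T_j$ be the set of values $2\operatorname{Re}z_1$ at the complex solutions of (5). Every element of $Y$ is a limit of elements of $T_j$ as $K\to\infty$. By (4), continuity of $v_j$ and finiteness of $X$, statement (3) holds for all sufficiently large $K$.

Statement (3) is a short formula in $1/K$. So Lemma 3 gives an integer $K$, with a polynomial-size circuit, for which it holds. For this $K$, (5) is the required quintic system.

Each of the $w$ rounds increases the size polynomially. ∎

## 5. Signs of large integers

We first recall a tool from [ABKM].

**Lemma 8.** Given a prime $p$ and a Boolean circuit that lists exponentially many elements of $\mathbb F_p$, their product can be computed in $\mathsf{FP}^{\mathsf{PP}}$.

*Proof.* With an $\mathsf{NP}$ oracle, test whether some factor is zero, factor $p-1$, and find a generator $\gamma$ of $\mathbb F_p^\times$. The sum of the discrete logarithms of the factors is a $\#\mathsf P$ function. It counts the triples $(a,k,k')$ with $0\le k'<k<p-1$ such that $\gamma^k$ is the $a$-th factor. Raise $\gamma$ to this sum. ∎

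Call a family of integers $(W_u)$, indexed by strings, *summable* if it has two properties:

- the bit length of $W_u$ is exponential in $|u|$;
- some $g\in\mathsf{GapP}^{\mathsf{PP}}$ satisfies $g(u,p)\equiv W_u\pmod p$ for all primes $p$ above a threshold $2^{\mathrm{poly}(|u|)}$.

The value $g(u,p)$ need not be reduced modulo $p$. The next lemma is a variant of the sign test in [Me]. It needs only large prime moduli.

**Lemma 9.** The sign of a summable integer can be computed in randomized polynomial time with a $\mathsf C_2\mathsf P$ oracle, with error probability at most $1/100$.

*Proof.* Write $W=W_u$. Let $M$ be the product of the primes in $(2^b,2^{b+1}]$, and let $p$ range over these primes. By Chebyshev's estimates, a polynomially large $b$ ensures that they exceed the threshold and that $8|W|<M\le2^{2^{b+2}}$.

Put $J=2^{b+2}+1$. For $0\le j\le J$, let
$$y_j=\frac{2^jW}M,\qquad t_{j,p}=g(u,p)\cdot\big(2^j(M/p)^{-1}\bmod p\big).$$
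By Lemma 8 and (F4), $t_{j,p}$ is a $\mathsf{GapP}^{\mathsf{PP}}$ function. By the Chinese remainder theorem, $I_j=y_j-\sum_pt_{j,p}/p$ is an integer.

For a polynomially large $h$, use the oracle to evaluate $\sum_pt_{j,p}\lfloor2^h/p\rfloor$. Dividing by $2^h$ approximates $\sum_pt_{j,p}/p$ within $1/100$. Write this approximation as $k_j+\rho_j$, with $k_j\in\mathbb Z$ and $-1/2\le\rho_j<1/2$. The integer $Z_j=I_j+k_j$ then satisfies
$$|y_j-Z_j-\rho_j|\le1/100.\tag{6}$$

For a prime $q>2^{b+1}$ we have
$$Z_j\equiv2^jg(u,q)M^{-1}-\sum_pt_{j,p}\,(p^{-1}\bmod q)+k_j\pmod q,$$
and the oracle lets us compute the right side. Since $Z_j$ has exponential bit length, a random prime $q$ with polynomially many bits tests whether $Z_j=0$, with exponentially small error.

By (6), $Z_0=0$. If $W=0$, then also $Z_J=0$. If $W\ne0$, then $|y_J|\ge2$ and so $Z_J\ne0$. In the latter case, bisection finds an index $j$ with $Z_j=0$ and $Z_{j+1}\ne0$; no monotonicity is needed for this. Then (6) gives $|y_{j+1}|\ge0.49$, hence $|y_j|\ge0.245$. It also gives $|y_j-\rho_j|\le0.01$. So $W$ has the sign of $\rho_j$. ∎

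## 6. Symmetric functions of spectra

Consider families $(\Omega_u)$ of integer polynomials whose variables are indexed by strings of polynomial length. There may be exponentially many variables. Call the family *explicit* if it has two properties:

- $\deg\Omega_u$ and $\log\|\Omega_u\|_1$ are exponential;
- some $g\in\mathsf{GapP}^{\mathsf{PP}}$ satisfies $g(u,p,y)\equiv\Omega_u(y)\pmod p$ for all primes $p$ above a threshold $2^{\mathrm{poly}(|u|)}$, and all Boolean circuits $y$ that assign to each variable a value in $\mathbb F_p$.

A family $\Omega'+\mathrm i\,\Omega''$ over $\mathbb Z[\mathrm i]$ is explicit if the integer families $\Omega'$ and $\Omega''$ are.

**Lemma 10.** The following hold over $\mathbb Z$ and over $\mathbb Z[\mathrm i]$.

(a) A product of exponentially many circuits, each computable in polynomial time from $u$ and its index, is explicit.

(b) Explicit families are closed under uniform exponential sums and uniform products of polynomially many factors.

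(c) They are closed under taking the coefficient of $X^k$, where $X$ is a variable and $k$ is given in binary.

*Proof.* The bounds on degrees and norms are immediate. Over $\mathbb Z$, (a) follows from Lemma 8 and (b) from (F4). For (c), if $p-1$ exceeds both $k$ and the degree, then
$$[X^k]\Omega\equiv-\sum_{\theta\in\mathbb F_p^\times}\theta^{-k}\,\Omega|_{X=\theta}\pmod p.\tag{7}$$
Over $\mathbb Z[\mathrm i]$, treat $\mathrm i$ as a variable. The two integer parts are then alternating sums of its even and its odd coefficients. ∎

Now fix $w$ quintic systems, the $j$-th in $m_j$ variables. Introduce variables $Y_{j,a}$ for $a\in\{0,\dots,4\}^{m_j}$. Let $\alpha=(\alpha_{j,a})$ list the $w$ spectra, each in an arbitrary order.

**Proposition 11.** Let $\Omega\in\mathbb Z[Y]$ be explicit and symmetric in each group $(Y_{j,a})_a$. Then $\Omega(\alpha)$ is an integer. It is summable, as a family indexed by the systems and the index of $\Omega$.

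*Proof.* Let $\varpi(z)=z(z-1)\cdots(z-4)$. Deform each system to
$$g_i(\tau,z)=(1-\tau)\varpi(z_i)+\tau\,(z_i^5-P_i(z))=0.$$
The leading term in $z$ is still $z_i^5$, so the quotient is free over $\mathbb Z[\tau]$. Let $\chi_j(\tau,X)\in\mathbb Z[\tau][X]$ be the characteristic polynomial of $z_1$ for the $j$-th system.

By the theorem on symmetric polynomials, evaluating $\Omega$ at the roots of the $\chi_j$ gives a polynomial $W(\tau)\in\mathbb Z[\tau]$, with $W(1)=\Omega(\alpha)$. Let $E$ be an exponential bound for $\deg\Omega$. The argument for (1) shows that the roots are $O(1+|\tau|)$ for complex $\tau$. Hence $\deg W\le E$. By (1), $W(1)$ has exponential bit length.

At $\tau=0$, the solutions of the $j$-th system are the points $a\in\{0,\dots,4\}^{m_j}$. At each of them the Jacobian matrix $g'=\partial g/\partial z$ is diagonal and invertible over $\mathbb Z[1/6]$. Start from $z=a$ and $U=g'(0,a)^{-1}$, and repeat the Newton updates
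$$z\leftarrow z-Ug(\tau,z),\qquad\text{then}\qquad U\leftarrow U\big(2I-g'(\tau,z)U\big).$$
After $k$ rounds, $g(\tau,z)\equiv0$ and $g'(\tau,z)U\equiv I$ modulo $\tau^{2^k}$. Indeed, Taylor's formula doubles the order of the first congruence, and the second update squares $I-g'U$.

The iterates converge to $5^{m_j}$ distinct power series solutions. This number equals the rank of the quotient, so their first coordinates $\alpha_{j,a}(\tau)$ list the roots of $\chi_j$ with multiplicity.

After $\lceil\log_2(E+1)\rceil$ rounds we have polynomials $\tilde\alpha_{j,a}\equiv\alpha_{j,a}\pmod{\tau^{E+1}}$. They have polynomial-size circuits over $\mathbb Z[1/6]$, computable from $(j,a)$. Thus $\Omega(\tilde\alpha(\tau))$ has exponential degree and agrees with $W$ modulo $\tau^{E+1}$. By (7), for all primes $p$ above an exponential threshold,
$$W(1)\equiv-\sum_{k=0}^E\ \sum_{\theta\in\mathbb F_p^\times}\theta^{-k}\,\Omega(\tilde\alpha(\theta))\pmod p.$$
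Given $p$ and $\theta$, a Boolean circuit for $(j,a)\mapsto\tilde\alpha_{j,a}(\theta)\bmod p$ can be built in polynomial time. By explicitness and (F4), the right side has a representative in $\mathsf{GapP}^{\mathsf{PP}}$. ∎

## 7. Rational approximation of the sign

We use a scaled form of the classical Newton iteration for the sign function.

**Lemma 12.** Given positive integers $h,\gamma,k$ in unary, one can construct in polynomial time circuits for $A,B\in\mathbb Z[X]$, with $A(0)=0$ and $B(0)=1$, that have the following property. If $z\in\mathbb C$ satisfies
$$2^{-2^h}\le|z|\le2^{2^h},\qquad|\operatorname{Re}z|\ge2^{-\gamma}|z|,$$
then $B(z)\ne0$ and $|A(z)/B(z)-\operatorname{sgn}\operatorname{Re}z|\le2^{-2^k}$.

*Proof.* Recall that $\psi(z)=2/(z+z^{-1})$. All maps below are odd, so assume $\operatorname{Re}z>0$. The sector $\Gamma=\{z\ne0:\operatorname{Re}z\ge2^{-\gamma}|z|\}$ is closed under inversion, addition and positive scaling. Hence $\psi(\Gamma)\subseteq\Gamma$. On $\Gamma$ we have $|z+z^{-1}|\ge2^{-\gamma}(|z|+|z|^{-1})$, and so
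$$\min(|z|,|z|^{-1})\le|\psi(z)|\le2^\gamma.$$
Thus, if $\big|\log_2|z|\big|\le2^l+\gamma$, then $z'=2^{2^{l-1}}\psi(z)$ satisfies $\big|\log_2|z'|\big|\le2^{l-1}+\gamma$. Apply this map for $l=h,\dots,1$. Afterwards $\big|\log_2|z|\big|\le\gamma+1$.

Now $\kappa=(1-z)/(1+z)$ satisfies
$$1-|\kappa|^2=\frac{4\operatorname{Re}z}{|1+z|^2}\ge2^{-2\gamma-1}.$$
Applying $\psi$ to $z$ squares $\kappa$. After $2\gamma+k+4$ further applications, $|\kappa|\le\exp(-2^{k+2})$. Hence $|z-1|\le4|\kappa|\le2^{-2^k}$.

To obtain the circuits, start from $(A,B)=(X,1)$. Implement $\psi$ by $(A,B)\mapsto(2AB,A^2+B^2)$, and implement the scalings by multiplying $A$. The denominator never vanishes, because $\pm\mathrm i\notin\Gamma$. ∎

## 8. Proof of Theorem 1

Apply Proposition 5, and let $\alpha=(\alpha_{j,a})$ list the spectra. Put $D_j=5^{m_j}$ and $N=wn$. For $1\le\nu\le N$, let $j(\nu)$ be the block of the $\nu$-th variable. The integer polynomials
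$$\hat G_l(t)=G_l(\psi(t))\prod_\nu(1+t_\nu^2)^4$$
have polynomial-size circuits, and they have the same signs as $G_l\circ\psi$ on $\mathbb R^N$. We will construct one summable integer whose sign decides (2).

### Step 1. A random direction

The *tests* are the following polynomials in $Y$:
$$Y_{j,a}-Y_{j,b}\qquad\text{and}\qquad\hat G_l\big((Y_{j(\nu),a_\nu}+Y_{j(\nu),a'_\nu})_{\nu\le N}\big).$$
They are indexed by $(j,a,b)$ and by $(l,\mathbf a,\mathbf a')$, respectively. Tests with different indices are treated as different. There are exponentially many tests.

The value of a test at $\alpha$ is an algebraic integer of degree at most $(\max_jD_j)^{2N}$. By (1), its conjugates have absolute value at most $2^{2^{\mathrm{poly}(s)}}$. A nonzero algebraic integer has norm at least 1 in absolute value. So every nonzero test value $z$ satisfies $\big|\log_2|z|\big|\le2^{\mathrm{poly}(s)}$.

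Choose $\omega=2^e+\mathrm i\lambda$, with $\lambda$ uniform in $\{1,\dots,2^e\}$. Fix $z\ne0$ and $\sigma\in\{\omega,\bar\omega\}$. At most one value of $\lambda$ gives $|\operatorname{Re}(\sigma z)|<|z|/4$. Indeed, if $|\operatorname{Im}z|\ge|z|/2$, then consecutive values of $\lambda$ change $\operatorname{Re}(\sigma z)$ by at least $|z|/2$. Otherwise $|\operatorname{Re}(\sigma z)|\ge2^e|z|(\sqrt3-1)/2$ for every $\lambda$.

Take $e$ polynomially large. Since $|\sigma|\le2^{e+1}$, with probability at least $0.99$ every nonzero test value $z$ satisfies
$$|\operatorname{Re}(\sigma z)|\ge2^{-e-3}|\sigma z|\qquad(\sigma=\omega,\bar\omega).\tag{8}$$
Assume this from now on.

Introduce a variable $s_{\sigma,Z}$ for each $\sigma$ and each test $Z$. Its *true value* is
$$s^*_{\sigma,Z}=\operatorname{sgn}\operatorname{Re}(\sigma Z(\alpha)).$$
By (8), this is zero exactly when $Z(\alpha)=0$. On $\{-1,0,1\}$, the three signs have the indicator polynomials
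$$\operatorname{pos}(s)=\frac{s^2+s}2,\qquad\operatorname{zero}(s)=1-s^2,\qquad\operatorname{neg}(s)=\frac{s^2-s}2.$$

### Step 2. Selecting roots by rank

Sort the $j$-th spectrum, with multiplicities, by increasing $\operatorname{Re}(\sigma z)$. By (8), only equal elements tie. Let $\beta^\sigma_{j,r}$ be the $r$-th element.

The spectrum is invariant under conjugation, and $\operatorname{Re}(\bar\omega\bar z)=\operatorname{Re}(\omega z)$. So $\beta^{\bar\omega}_{j,r}$ is the conjugate of $\beta^\omega_{j,r}$. Therefore
$$T_j=\{t_{j,r}:1\le r\le D_j\},\qquad\text{where }t_{j,r}=\beta^\omega_{j,r}+\beta^{\bar\omega}_{j,r}.$$

With two new variables $U,V$, define
$$F^\sigma_{j,a}=\prod_b\Big(\operatorname{pos}(s_{\sigma,(j,a,b)})\,U+\operatorname{zero}(s_{\sigma,(j,a,b)})\,V+\operatorname{neg}(s_{\sigma,(j,a,b)})\Big).$$
At $s^*$ this product equals $U^kV^\mu$. Here $k$ is the number of elements strictly before $\alpha_{j,a}$, and $\mu$ is its multiplicity. Put
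$$E^\sigma_{j,r,a}=\sum_{\substack{0\le k<r\le k+\mu\\ \mu\le D_j}}[U^kV^\mu]\ \frac1\mu F^\sigma_{j,a}.$$
At $s^*$ this equals $1/\mu$ if $\alpha_{j,a}=\beta^\sigma_{j,r}$, and $0$ otherwise. As a function of $a$, it is thus a probability distribution on the copies of $\beta^\sigma_{j,r}$.

For a vector of ranks $\mathbf r=(r_\nu)$, define
$$b_{\mathbf r,l}=\sum_{\mathbf a,\mathbf a'}\operatorname{pos}\big(s_{\omega,(l,\mathbf a,\mathbf a')}\big)\prod_{\nu=1}^NE^\omega_{j(\nu),r_\nu,a_\nu}\,E^{\bar\omega}_{j(\nu),r_\nu,a'_\nu}.\tag{9}$$
This is the trace announced in the introduction: the sum runs over the zeros of $2N$ univariate polynomials in separated variables.

At $s^*$, the weights in (9) sum to 1. Every term of nonzero weight tests the same real number $\hat G_l((t_{j(\nu),r_\nu})_\nu)$. Since $\operatorname{Re}\omega>0$, the value $b_{\mathbf r,l}(s^*)$ is $1$ if this number is positive, and $0$ otherwise.

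### Step 3. Removing the alternations

The right side of (2) is now an AND/OR tree of depth $2w$ and exponential size, whose leaves are the bits $b_{\mathbf r,l}(s^*)$. The first $w$ levels choose the ranks, and the other $w$ levels come from $\Lambda$. Index the inputs of each gate by strings of a common polynomial length.

We use the standard probabilistic polynomials for such trees [To, Ta]. Sample independent sets $S_1,\dots,S_H$ as in (F5). Replace each OR gate with inputs $(x_\iota)$ by
$$1-\prod_{i=1}^H\Big(1-\sum_{\iota\in S_i}x_\iota\Big),$$
and treat AND gates by De Morgan's law.

On Boolean inputs this expression is correct if all inputs vanish. It is also correct if some $S_i$ contains exactly one nonzero input. Take $H$ polynomially large. By a union bound, with probability at least $0.99$ every gate is correct on its true inputs.

In that event, the resulting polynomial $\Psi$ in the variables $s_{\sigma,Z}$ satisfies
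$$\Psi(s^*)=\begin{cases}1&\text{if $\Phi$ is true,}\\0&\text{if $\Phi$ is false.}\end{cases}$$

### Step 4. Replacing signs by rational functions

Both $\deg\Psi$ and $\log\|\Psi\|_1$ are exponential. Changing each coordinate of $s^*$ by at most $\delta\le1$ changes $\Psi$ by at most
$$\delta\,\|\Psi\|_1\,(\deg\Psi)\,2^{\deg\Psi}.$$
This is less than $1/4$ for $\delta=2^{-2^k}$, with $k$ polynomially large.

Take $A,B$ from Lemma 12, with this $k$, with $\gamma=e+3$, and with $h$ large enough for all the nonzero numbers $\sigma Z(\alpha)$. Substitute
$$s_{\sigma,Z}=\frac{A(\sigma Z(Y))}{B(\sigma Z(Y))}\tag{10}$$
in $\Psi$, and call the resulting rational function $\tilde\Psi(Y)$. No denominator in (10) vanishes at $\alpha$, and zero test values are reproduced exactly. Hence
$$|\tilde\Psi(\alpha)-\Psi(s^*)|<1/4.\tag{11}$$

The function $\tilde\Psi$ is symmetric in each group $(Y_{j,a})_a$. Indeed, after the substitution, permuting a group only permutes the terms of each sum (9). The sets $S_i$ do not involve the indices $a$.

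### Step 5. Clearing denominators

Put
$$\Delta=\prod_jD_j!\ \cdot\prod_{\sigma,Z}2B(\sigma Z)^2.$$
By Lemma 10(a), $\Delta$ is explicit. Its coefficients are integers, because the factors for $\omega$ and $\bar\omega$ have conjugate coefficients. It is symmetric in each group. So $\Delta(\alpha)$ is an integer, and it is nonzero.

Say that a family of rational functions has *weight $d$* if multiplying it by $\Delta^d$ gives an explicit family of polynomials over $\mathbb Z[\mathrm i]$. By Lemma 10, coefficient extraction in $U,V$ and exponential sums preserve the weight. Weights add in products of polynomially many factors. A weight can be raised by any polynomial amount.

After the substitution (10), each $\mu^{-1}F^\sigma_{j,a}$ has weight 1. To see this, note that the factors of $F^\sigma_{j,a}$ involve distinct tests $Z$. The factor $2B(\sigma Z)^2$ of $\Delta$ turns the corresponding factor of $F^\sigma_{j,a}$ into
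$$(A^2+AB)\,U+2(B^2-A^2)\,V+(A^2-AB),$$
where $A$ and $B$ are evaluated at $\sigma Z$. Division by $\mu$ deletes one factor of $D_j!$. So $\Delta\mu^{-1}F^\sigma_{j,a}$ is a single exponential product of small circuits, and Lemma 10(a) applies. In the same way, each $\operatorname{pos}(s_{\sigma,Z})$ has weight 1.

It follows that $E^\sigma_{j,r,a}$ has weight 1 and that $b_{\mathbf r,l}$ has weight $2N+1$. Therefore $\tilde\Psi$ has the polynomially bounded weight $d=(2N+1)H^{2w}$. The operations of Lemma 10 have been nested only a bounded number of times. Thus
$$\Delta^{2d}\,(2\tilde\Psi-1)=\Omega'+\mathrm i\,\Omega'',$$
where $\Omega',\Omega''\in\mathbb Z[Y]$ are explicit families, indexed by the input and the random choices. Both are symmetric in each group.

By Proposition 11, $\Omega'(\alpha)$ and $\Omega''(\alpha)$ are summable integers. In particular,
$$\Omega'(\alpha)=\Delta(\alpha)^{2d}\,\operatorname{Re}\big(2\tilde\Psi(\alpha)-1\big).$$
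By (11), this integer is positive if $\Phi$ is true and negative if $\Phi$ is false.

### The algorithm

Construct the systems of Proposition 5. Sample $\omega$ and $S_1,\dots,S_H$. Compute the sign of $\Omega'(\alpha)$ by Lemma 9, and accept if it is positive. This takes polynomial time with a $\mathsf C_2\mathsf P$ oracle, and the total error probability is at most $0.03$.

Hence $\Sigma_w\mathbb R\subseteq\mathsf{BPP}^{\mathsf C_2\mathsf P}$ for every $w$. Since the inclusion $\mathsf{BPP}\subseteq\mathsf{PP}$ relativizes, this class is contained in $\mathsf C_3\mathsf P$. ∎
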